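\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\mfM}{\mathfrak M}
\newcommand{\mfX}{\mathfrak X}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Ra}{\mathrm R}
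\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}

\title[Baily--Borel compactification of supermoduli]
{Supermoduli Space Has a Baily--Borel Compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the super Hodge line bundle is semiample on both parity
components of the compactified supermoduli stack, in every genus \(g\geq2\).
The ring of super modular forms is therefore finitely generated, and it defines
a canonical projective compactification of supermoduli space. For \(g\geq3\)
this compactification contracts the Neveu--Schwarz boundary and keeps the Ramond
divisor, while the classical Satake compactification has no super extension.
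\end{abstract}

\maketitle

\section{Introduction}

A super Riemann surface has dimension \(1|1\) and carries a maximally
non-integrable odd distribution \cite{WittenNotes}. Setting the odd parameters
to zero leaves a spin curve, so the moduli stack \(\mfM_g^\pm\) thickens the
stack \(\cS_g^\pm\) of even or odd spin curves in \(2g-2\) odd directions.
Classical moduli theory rests on two compactifications. One is that of Deligne
and Mumford, whose counterpart is the stack \(\overline{\mfM}_g^\pm\) of stable
supercurves \cite{FKP}. The other is the Satake, or Baily--Borel,
compactification \cite{BB}. It is the projective spectrum of the ring of modular
forms, and it exists because the Hodge line bundle \(\lambda\) is semiample.

In superstring theory the role of \(\lambda\) is taken by the \emph{super Hodge
bundle} \(\cB:=\Ber R\pi_*\cO\), where \(\pi\) is the universal supercurve. The
chiral superstring measure is an isomorphism
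\begin{equation}\label{eq:mumford}
   \cB^5\simeq K_{\overline{\mfM}_g^\pm}(2\Delta_\NS+\Delta_\Ra),
\end{equation}
where \(\Delta_\NS\) and \(\Delta_\Ra\) are the Neveu--Schwarz and Ramond
boundary divisors \cite[Theorem B]{FKP}. We call
\[
   R_g^\pm:=\bigoplus_{k\geq0}H^0\bigl(\overline{\mfM}_g^\pm,\cB^k\bigr)
\]
the ring of \emph{super modular forms}. The two obvious sources of such forms
are inadequate. Classical forms cannot be pulled back, because supermoduli space
is not projected for \(g\geq3\) \cite{DW,CN,DN,CDN}. The superperiod matrix has
poles along the theta-null divisor and is undefined on the odd component. Nor is
there a formal argument: ampleness passes to nilpotent thickenings, but
semiampleness does not.

In this paper we show that the Baily--Borel construction nevertheless works for
supermoduli, in all genera and both parities. Its outcome is not a thickening of
the classical Satake compactification, and we prove that for \(g\geq3\) no such
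thickening exists. As in the classical theory, it is the coarse space
\(\bM_g^\pm\) of \(\mfM_g^\pm\) that is compactified. This space is non-reduced:
it retains all invariant functions of the odd moduli. We write
\(\overline{\bM}_g^\pm\) for the coarse space of \(\overline{\mfM}_g^\pm\), and
\(\delta_\Ra\) for the class of \(\Delta_\Ra\) on \(\overline{\cS}_g^\pm\).

\begin{theorem}[Main theorem]\label{thm:main}
Let \(g\geq2\). The following hold for each of the two parities.
\begin{enumerate}
\item The line bundle \(\cB\) is semiample on \(\overline{\mfM}_g^\pm\), and the
ring \(R_g^\pm\) is finitely generated.
\item The morphism \(\overline{\bM}_g^\pm\to\Proj R_g^\pm\) is an open embedding
away from \(\Delta_\NS\), so that \(\Proj R_g^\pm\) is a projective
compactification of \(\bM_g^\pm\). For \(g\geq3\) it contracts every component
of \(\Delta_\NS\), and the irreducible divisor \(\Delta_\Ra\) is the only
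boundary divisor that survives.
\item Let \(g\geq3\). The Satake compactification of the spin moduli space is
not the reduction of any complex superspace extending \(\bM_g^\pm\). All the
classes
\[
   a\lambda-b\delta_\Ra,\qquad a,b\in\Z,\quad a\geq12b\geq0,
\]
are semiample on \(\overline{\cS}_g^\pm\), but a positive multiple of such a
class lifts to a semiample line bundle on \(\overline{\mfM}_g^\pm\) if and only
if \(a=12b\). For \(g\geq5\), the boundary of every projective compactification
of \(\bM_g^\pm\) contains a divisor.
\item For \(g\geq3\), the ring \(\bigoplus_{k\geq0}H^0(\mfM_g^\pm,\cB^k)\) of
holomorphic sections with no condition at the boundary is not finitely
generated.
\end{enumerate}
\end{theorem}

Proposition \ref{prop:curves} lists the contracted curves: the contraction
forgets the positions of the Neveu--Schwarz nodes and the moduli of the odd
elliptic components. By \eqref{eq:mumford}, the Berezinian pluridensities with
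the poles of the superstring measure also form a finitely generated ring, with
the same projective spectrum. The last two items come from a rigidity statement,
Theorem \ref{thm:rigidity}, which strengthens the non-projectedness theorems of
Corr\^ea--Noja \cite{CN} and Corr\^ea--Donagi--Noja \cite{CDN} for \(g\geq3\).

The proof has two parts. For semiampleness, we twist the structure sheaf of a
supercurve by a local system \(\eta\) of order at most two. This produces a Prym
superperiod matrix, regular wherever the twisted spin bundle has no sections. A
suitable twist exists at every stable supercurve, of either parity, and it does
not change the square of the Berezinian of cohomology there. Evaluating Siegel
modular forms on these matrices and summing over \(\eta\) gives explicit super
modular forms without common zeros. For rigidity, we compute the first-order
smoothing of an odd elliptic tail, and find that no function defined near the
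Satake boundary can depend on the modulus of the tail.

Several ingredients have precedents. The multiplicativity of the Berezinian is
due to Voronov \cite{Voronov}. For the trivial twist, the behaviour of
superperiods near the theta-null divisor, and near stable curves with
ineffective spin structure, is due to Felder--Kazhdan--Polishchuk
\cite{FKP-per,FKP-boundary}. Our use of a two-term complex follows an argument
of Deligne reported in \cite[Section 2.2]{FKP-boundary}. The sum over twists
imitates the partition function of a \(\Z/2\)-orbifold \cite{DVV}, and a Prym
superperiod occurs in genus two in \cite{ADP}. The rigidity statement is a
geometric form of the constancy of the Witten index \cite{WittenIndex,ST}. It
uses the elliptic-tail test curve of \cite{CN}, and our exclusion of poles
adapts two arguments of \cite{CDN}. Classical analogues are Keel's infinitesimal
obstruction to semiampleness \cite{Keel} and Shepherd-Barron's contraction of
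slope \(12\) for abelian varieties \cite{SB}. An unpublished manuscript of Ott,
Polishchuk and Peng on projectivity of coarse supermoduli is cited in
\cite{Ott}; we have not seen it and do not use it.

Section \ref{sec:charts} introduces the boundary charts and the twists, and
Section \ref{sec:ber} compares twisted and untwisted Berezinians. In Section
\ref{sec:lift} we construct the super modular forms and prove semiampleness.
Section \ref{sec:contraction} describes the contraction. Section
\ref{sec:rigidity} proves the rigidity theorem and its consequences. Theorem
\ref{thm:main} is deduced in Section \ref{sec:proof}.

\section{The super Hodge bundle and the boundary charts}\label{sec:charts}

\subsection{Conventions}

Fix \(g\geq2\) and a parity \(\eps\), and set
\[
   \mfX:=\overline{\mfM}_g^\eps,\qquad X:=\overline{\cS}_g^\eps,\qquad
   \mfM:=\mfM_g^\eps,\qquad R:=R_g^\eps .
\]
By \cite[Theorem A]{FKP}, \(\mfX\) is a smooth proper Deligne--Mumford
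superstack with bosonic truncation \(X\). Let \(J\) be the ideal generated by
odd functions, so that \(J^{2g-1}=0\), and put \(\cF:=J/J^2\). A point of \(X\)
is a stable curve \(C\) with a torsion-free spin sheaf \(L\). A node is Ramond
if \(L\) is locally free there, and Neveu--Schwarz (NS) otherwise. The boundary
class of \(\overline{\cM}_g\) pulls back to \(\delta_\NS+\delta_\Ra\), where
\(\delta_\NS=2[\Delta_\NS]\). The divisor \(\Delta_\Ra\) is irreducible
\cite{Cornalba}.

Line bundles have rank \(1|0\). A line bundle is \emph{semiample} if a positive
power of it is generated by even global sections. For a coherent sheaf
\(\mathcal G\) on a family of supercurves, flat over the base, we put
\(B(\mathcal G):=\Ber R\pi_*\mathcal G\). We regard these lines as even. This
makes some canonical isomorphisms ambiguous by a sign, which disappears on
squaring. We work in the analytic topology unless otherwise stated. Holomorphic
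sections of \(\cB^k\) on \(\mfX\) are algebraic, by GAGA applied to the
\(J\)-adic filtration.

The even functions \(\cO^\ev\) on the charts of \(\mfX\) define an ordinary
non-reduced proper Deligne--Mumford stack; compare \cite{CV}. We denote its
coarse space by \(\overline\bM\), the open part corresponding to \(\mfM\) by
\(\bM\), and the reduction of \(\bM\) by \(\bS\). The automorphism \(-1\) of
\(L\) acts on each chart as the parity involution. Hence invariant functions,
and global sections of \(\cB^k\), are automatically even.

\begin{lemma}\label{lem:class}
In \(\Pic(X)\otimes\Q\) one has \(8\,\cB|_X=12\lambda-\delta_\Ra\).
\end{lemma}

\begin{proof}
Over \(X\) the structure sheaf of the supercurve is \(\cO_C\oplus\Pi L\), so
\(\cB|_X=\lambda-c_1(R\pi_*L)\). The degree-one part of Chiodo's formula
\cite{Chiodo} is
\[
   c_1(R\pi_*L)=-\tfrac1{24}\kappa_1-\tfrac1{24}\delta_\NS+\tfrac1{12}\delta_\Ra .
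\]
Now substitute Mumford's relation \(\kappa_1=12\lambda-\delta_\NS-\delta_\Ra\).
\end{proof}

\subsection{Twists near a stable supercurve}\label{subsec:twists}

Let \(x=(C,L)\in X\). We use Deligne's description of the deformations of a node
\cite[Section 3]{FKP}. There is a chart \(S_0\to\mfX\) centred at \(x\), which
is a super polydisc whose even coordinates include one parameter \(t_e\) for
each node \(e\). Near an NS node the universal supercurve is
\begin{equation}\label{eq:NS}
   z_1z_2=-t_e^2,\qquad z_1\theta_2=t_e\theta_1,\qquad
   z_2\theta_1=-t_e\theta_2,\qquad\theta_1\theta_2=0,
\end{equation}
with distribution generated by \(\partial_{\theta_j}+\theta_j\partial_{z_j}\) on
the \(j\)-th branch. Near a Ramond node it is \(z_1z_2=t_e\), with one odd
coordinate \(\theta\). On the central fibre \(\theta_j\) is a square root of
\(dz_j\), and \(\theta\) is a square root of \(dz_1/z_1=-dz_2/z_2\).

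Define a finite cover \(S\to S_0\) by \(t_e=u_e^2\) at the Ramond nodes, and put
\(u_e:=it_e\) at the NS nodes. Let \(\pi:\Sigma\to S\) be the induced family and
\(S^\circ:=\{\prod_eu_e\neq0\}\). We shrink \(S\) around the origin whenever
necessary. Every node now has a neighbourhood \(N_e\subset\Sigma\), its
\emph{neck}, which is the quotient of
\[
   \widetilde N_e:=\{w_1w_2=u_e\}\times\C^{0|1}
   \qquad\text{by}\qquad
   (w_1,w_2,\vartheta)\longmapsto(-w_1,-w_2,\pm\vartheta).
\]
Here \(z_j=w_j^2\). At a Ramond node the sign is \(+\) and \(\theta=\vartheta\).
At an NS node the sign is \(-\), and \(\theta_1=w_1\vartheta\),
\(\theta_2=-iw_2\vartheta\). The family \(\Sigma\) is the union of the necks and
of an open set, the \emph{body}, which is topologically trivial over \(S\) and
meets each neck in two families of annuli. The function \(z_j\) is invertible on
the \(j\)-th annulus.

A \emph{twist} on a smooth curve is a local system \(\eta\) with fibre \(\Z\).
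There are \(2^{2g}\) twists up to isomorphism, including the trivial one. A
twist on one smooth fibre of \(\Sigma\) extends to the body. Call the node \(e\)
\emph{twisted} if \(\eta\) has monodromy \(-1\) along the vanishing cycle
\(\gamma_e\). If \(e\) is untwisted, \(\eta\) extends over \(N_e\) as a constant
system. If \(e\) is twisted, it extends away from the node as the sign system of
\(\widetilde N_e\to N_e\). In particular all twists are defined over the whole
of \(S^\circ\).

Set \(\cO_\eta:=\cO_\Sigma\otimes\eta\), and extend this sheaf across each
twisted node by the anti-invariant functions on \(\widetilde N_e\). Then
\(\cO_\eta\) is coherent and flat over \(S\), and there is a multiplication
\(\cO_\eta\otimes\cO_\eta\to\cO_\Sigma\). On the central fibre we write
\[
   \cO_\eta|_C=P_\eta\oplus\Pi L_\eta .
\]
Here \(\cO_C\oplus P_\eta\) is the structure sheaf of an admissible double cover
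of \(C\), and \(L_\eta\) is a limit of twisted spin bundles. By flatness,
\(\chi(P_\eta)=1-g\) and \(\chi(L_\eta)=0\). If \(\eta\) is nontrivial, the
cover is connected and \(H^0(C,P_\eta)=0\).

\begin{lemma}\label{lem:good-twist}
There is a twist \(\eta\) whose twisted nodes are exactly the Ramond nodes and
for which \(H^0(C,L_\eta)=0\).
\end{lemma}

\begin{proof}
Every smooth curve has a theta characteristic without sections, because the
theta constants have no common zero \cite{Igusa}. Choose one on each component
of the normalization \(\nu:C^\nu\to C\), and call the resulting line bundle
\(M\). Away from the nodes, \(L\) and \(M\) are square roots of the canonical
bundle, so \(M=L\otimes\eta\) for a local system \(\eta\) with fibre \(\Z\).
Near a branch of a node, \(M\) is generated by \(\sqrt{dz_j}\). Hence \(\eta\)
has monodromy \(+1\) around both branches of an NS node and \(-1\) around both
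branches of a Ramond node. It therefore extends to a twist on the nearby smooth
fibres, with the required twisted nodes. At every node, \(L_\eta\) is generated
by \(w_1\vartheta\) and \(w_2\vartheta\), which are nonzero constant multiples
of \(\sqrt{dz_1}\) and \(\sqrt{dz_2}\). Thus \(L_\eta=\nu_*M\).
\end{proof}

\section{The Berezinian of a twist}\label{sec:ber}

We first recall Voronov's isomorphism \cite{Voronov}, since its construction is
needed at the boundary. Call a divisor \emph{simple} if it is a disjoint union
of relative effective Cartier divisors of degree one in the smooth locus.

\begin{lemma}\label{lem:voronov}
For line bundles \(\cL,\cM\) on a family of smooth supercurves, there is an
isomorphism
\[
   B(\cL)\otimes B(\cM)\xrightarrow{\ \sim\ }B(\cL\otimes\cM)\otimes B(\cO),
\]
canonical up to sign and compatible with base change.
\end{lemma}

\begin{proof}
We work locally on the base \(T\). A divisor of degree one has structure sheaf
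\(\cO_T[\theta]\). Multiplication by an even unit \(a+\theta\alpha\) on this
module is triangular with diagonal \((a|a)\), so it has Berezinian \(1\).
Consequently, if \(D\) is simple, all even isomorphisms between two line bundles
on \(D\) induce the same isomorphism of their Berezinians.

Choose an even meromorphic section \(m\) of \(\cM\) with divisor \(D-D'\), where
\(D\) and \(D'\) are simple and disjoint. The inclusions
\(\cL\xrightarrow{m}\cL\otimes\cM(D')\hookleftarrow\cL\otimes\cM\) give
\[
   B(\cL\otimes\cM)\otimes B(\cL)^{-1}\simeq B(\cO_D)\otimes B(\cO_{D'})^{-1}.
\]
Comparing with the case \(\cL=\cO\) defines an isomorphism \(\varphi_m\) as in
the statement.

Let \(l\) be a section of \(\cL\) of the same kind, whose divisor is disjoint
from that of \(m\). We may use \(l\) to trivialize \(\cL\) along \(\dv m\), and
conversely. The four bundles become \(\cO\), \(\cO(\dv l)\), \(\cO(\dv m)\) and
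\(\cO(\dv l+\dv m)\). Both \(\varphi_m\) and \(\varphi_l\) then express the
additivity of \(B\) for two modifications with disjoint supports, so
\(\varphi_m=\pm\varphi_l\). One section \(l\) serves for any two choices of
\(m\), which proves independence of \(m\).
\end{proof}

Taking \(\cL=\cM=\cO_\eta\), we obtain over \(S^\circ\) an isomorphism
\[
   \varphi_\eta:B(\cO_\eta)^2\longrightarrow\cB^2 ,
\]
canonical up to sign.

\begin{proposition}\label{prop:comparison}
The map \(\varphi_\eta\) extends holomorphically to \(S\). If no NS node is
twisted, the extension is an isomorphism.
\end{proposition}

\begin{proof}
Choose a simple divisor \(D'\subset\Sigma\) of large degree on every component
of \(C\). Then \(P_\eta(D')\) is globally generated, and \(\cO_\eta(D')\) has no
\(H^1\) on the central fibre. A general section of \(P_\eta(D')\) has simple
zeros on the smooth locus and does not vanish on \(D'\) or at the untwisted
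nodes. At each twisted node its linear term is \(aw_1+bw_2\) with \(ab\neq0\).
Lift it to an even section \(m\) of \(\cO_\eta(D')\). Since \(m\) is not a zero
divisor on the central fibre, we get exact sequences
\[
   0\to\cO\xrightarrow{m}\cO_\eta(D')\to Q^-\to0,
   \qquad
   0\to\cO_\eta\xrightarrow{m}\cO(D')\to Q^+\to0,
\]
with \(Q^\pm\) finite and flat over \(S\). The contributions of \(D'\) cancel as
in Lemma \ref{lem:voronov}, leaving an isomorphism on all of \(S\),
\[
   B(\cO_\eta)^2\otimes\cB^{-2}\simeq B(Q^-)\otimes B(Q^+)^{-1}.
\]
Under it, \(\varphi_\eta\) is the inverse of the Berezinian of any even
isomorphism of \(\cO_\Sigma\)-modules \(Q^+\to Q^-\) over \(S^\circ\). Away from
the twisted nodes such an isomorphism exists over \(S\).

Near a twisted node, \(Q^+\) and \(Q^-\) are the invariant and anti-invariant
parts of \(\cO_{\widetilde N_e}/(m)\). This quotient is free over \(\cO_S\) with
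basis \(1,w_1,\vartheta,w_1\vartheta\), as one sees on the central fibre. Over
\(S^\circ\) the function \(w_1\) is invertible, so we may use multiplication by
\(w_1\) as the isomorphism.

At a Ramond node it carries the basis \((1\,|\,\vartheta)\) of \(Q^+\) to the
basis \((w_1\,|\,w_1\vartheta)\) of \(Q^-\), and contributes a unit. At an NS
node the bases are \((1\,|\,w_1\vartheta)\) and \((w_1\,|\,\vartheta)\). The
matrix is triangular with diagonal \((1\,|\,c)\), where \(c\in\cO_S\) is the
coefficient of \(\vartheta\) in \(w_1^2\vartheta\). The inverse of its
Berezinian is the holomorphic function \(c\).
\end{proof}

\section{The Prym lift}\label{sec:lift}

\subsection{Twisted superperiods}

Let \(\eta\) be a twist. Put \(h=h(\eta):=g\) if \(\eta\) is trivial, and
\(h:=g-1\) otherwise. For \(s\in S^\circ\), Poincar\'e duality makes
\[
   \Lambda:=H^1(C_s,\eta)/\text{torsion}
\]
a unimodular symplectic lattice of rank \(2h\). Choose a symplectic basis
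\(a_1,\dots,a_h,b_1,\dots,b_h\). There is a natural map
\(\Lambda\otimes\cO_S\to R^1\pi_*\cO_\eta\), defined locally on \(S^\circ\).

Let \(G_\eta\subset S^\circ\) be the open set where
\(H^0(C_s,L_s\otimes\eta)=0\). It is dense if \(L_s\otimes\eta\) is even, and
empty otherwise. On \(G_\eta\), cohomology and base change show that
\(\pi_*\cO_\eta\) is \(0\) or \(\cO_S\), and that \(R^1\pi_*\cO_\eta\) is free
on the images of the \(a_i\). Hence
\[
   \Theta:=(a_1\wedge\dots\wedge a_h)^{-1}
\]
is a frame of \(B(\cO_\eta)\). Define a matrix \(\Omega\) of even functions by
requiring that \(b_i+\sum_j\Omega_{ij}a_j\) map to zero in
\(R^1\pi_*\cO_\eta\). Its reduction is the period matrix of the Jacobian or of
the Prym variety. We fix the sign of the symplectic form so that this reduction
has positive imaginary part.

\begin{lemma}
The matrix \(\Omega\) is symmetric.
\end{lemma}

\begin{proof}
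On a family of smooth supercurves, with relative Berezinian \(\omega\), the
superconformal derivative gives an exact sequence
\(0\to\pi^{-1}\cO_S\to\cO_\Sigma\to\omega\to0\). Tensor it with \(\eta\). A
class \(v\) in the kernel of \(\Lambda\otimes\cO_S\to R^1\pi_*\cO_\eta\) is then
the coboundary of a section \(\alpha\) of \(\pi_*(\omega\otimes\eta)\). For any
class \(v'\), the cup product \(v'\cup v\) is, up to sign, the coboundary of
\(v'\alpha\in R^1\pi_*\omega\). The product \(v'\alpha\) depends only on the
image of \(v'\) in \(R^1\pi_*\cO_\eta\). The kernel is therefore isotropic,
which is the assertion.
\end{proof}

By linear algebra, a change of symplectic basis replaces \(\Omega\) and
\(\Theta\) by \((A\Omega+B)(C\Omega+D)^{-1}\) and
\(\det(C\Omega+D)^{-1}\Theta\), for an integral symplectic matrix with blocks
\(A,B,C,D\). Thus the following section involves no choices.

\begin{definition}
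Let \(f\) be a Siegel modular form for \(\mathrm{Sp}_{2h}(\Z)\) of weight \(k\)
divisible by \(4\), holomorphic at the cusp if \(h=1\). If \(L_s\otimes\eta\) is
even, define a section of \(\cB^k\) on \(G_\eta\) by
\[
   \sigma_\eta(f):=f(\Omega)\,\varphi_\eta(\Theta^2)^{k/2}.
\]
If \(L_s\otimes\eta\) is odd, put \(\sigma_\eta(f):=0\).
\end{definition}

\subsection{The behaviour at the boundary}

Assume that \(L_s\otimes\eta\) is even. For each untwisted node \(e\),
trivialize \(\eta\) on \(N_e\), and let \(c_e\in\Lambda\) be Poincar\'e dual to
\(\gamma_e\). These classes span an isotropic sublattice, say of rank \(r\).
Choose the symplectic basis so that \(a_1,\dots,a_r\) span its saturation. Then
\(a_i(\gamma_e)=0\) for all \(i\), and
\[
   c_e=\pm\sum_jn_{e,j}a_j,\qquad n_{e,j}:=b_j(\gamma_e).
\]
The column vectors \(n_e\in\Z^h\) span \(\Q^r\oplus0\). Put
\[
   \Omega_{\log}(u):=\sum_{e\text{ untwisted}}\frac{\log u_e}{\pi i}\,
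   n_en_e^{\mathsf T}.
\]

\begin{proposition}\label{prop:periods}
There are a frame \(\mathbf e\) of \(B(\cO_\eta)\) on \(S\), an even holomorphic
function \(\rho\), and symmetric matrices \(\Psi,\Xi\) of even holomorphic
functions on \(S\), such that on \(G_\eta\)
\[
   \Theta=\rho\,\mathbf e,\qquad
   \Omega=\Omega_{\log}(u)+\Psi+\rho^{-1}\Xi .
\]
The entries of \(\Xi\) lie in \(J^2\). The lower right block \(\Psi''\) of
\(\Psi(0)\), of size \(h-r\), has positive definite imaginary part. If
\(H^0(C,L_\eta)=0\), then \(\rho=1\) and \(\Xi=0\).
\end{proposition}

\begin{proof}
We first show that the images of
\[
   a_i\qquad\text{and}\qquad
   \tilde b_i:=b_i+\sum_j\Omega_{\log}(u)_{ij}\,a_j
\]
in \(R^1\pi_*\cO_\eta\) extend holomorphically to \(S\). Cover \(\Sigma\) by the
necks and by families of small discs in the body. On a smooth fibre, \(a_i\)
restricts to zero on every neck, since a twisted neck has no cohomology with
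coefficients in \(\eta\otimes\C\). So \(a_i\) is represented by a locally
constant \v Cech cocycle for this cover. All overlaps lie in the body, and
therefore this cocycle is defined over the whole of \(S\).

On an untwisted neck, the image of \(b_i\) is trivialized by the multivalued
function \(n_{e,i}\log z_1/2\pi i\). It is thus represented by a cocycle which
is locally constant, except that a branch of this function is added on the
overlaps with \(N_e\). On the second annulus \(\log z_1=2\log u_e-\log z_2\).
Deleting the terms \(2\log u_e\) gives a cocycle holomorphic over \(S\), and
changes the class by \(\sum_e\pm n_{e,i}c_e\log u_e/\pi i\). The result is
\(\tilde b_i\), the signs being those of the Picard--Lefschetz formula.

On the central fibre we are in the classical situation \cite{Fay,Beauville}. The
normalization sequence exhibits \(H^1(C,P_\eta)\) as an extension of the
corresponding group on \(C^\nu\) by the span of the \(c_e\). The classes
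\(a_i,b_i\) with \(i>r\) form a symplectic basis of the twisted rational
cohomology of \(C^\nu\). By the Riemann relations on its double cover, the
\(a_i\) span \(H^1(C,P_\eta)\). As this space has dimension \(h\), they form a
basis.

Represent \(R\pi_*\cO_\eta\) by a two-term complex of free modules whose
differential vanishes at the origin. If \(\eta\) is trivial, split off the
constants \(\cO_S\) by means of a section of \(\pi\). With
\(p:=h^0(L_\eta)=h^1(L_\eta)\), what remains is
\[
   \begin{pmatrix}\beta\\ D\end{pmatrix}:
   \cO_S^{0|p}\longrightarrow\cO_S^{h|p},
\]
where \(\beta\) has odd entries and \(D\) has even entries. By the preceding
paragraph, we may take lifts of the \(a_i\) as the even basis vectors of the
target. Let \(\mathbf e\) be the frame of \(B(\cO_\eta)\) given by these bases.
The matrix \(D\) is invertible on \(G_\eta\), and there
\[
   \Theta=\Ber\begin{pmatrix}1&\beta\\0&D\end{pmatrix}^{-1}\mathbf e
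   =\det(D)\,\mathbf e .
\]
Put \(\rho:=\det D\). Lift the \(\tilde b_i\) to the columns of a holomorphic
matrix \(\binom{H}{\alpha}\), with \(\alpha\) odd. In the cokernel they become
the columns of \(H-\beta D^{-1}\alpha\). Hence
\[
   \Omega-\Omega_{\log}(u)=-H+\rho^{-1}\beta\operatorname{adj}(D)\,\alpha .
\]
The left side is symmetric, so we may take for \(\Psi\) and \(\Xi\) the
symmetric parts of \(-H\) and \(\beta\operatorname{adj}(D)\alpha\). The block
\(\Psi''\) is the twisted period matrix of \(C^\nu\), which gives the
positivity. The last assertion is the case \(p=0\).
\end{proof}

We use three standard facts on Siegel modular forms \cite{BB,Freitag}. Such a
form is bounded on every region \(\operatorname{Im}Z\geq c\cdot\mathrm{Id}\)
with \(c>0\). As the imaginary part of the upper left \(r\times r\) block of
\(Z\) tends to infinity, \(f(Z)\) tends to \((\Phi^rf)(Z'')\), where \(\Phi\) is
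the Siegel operator and \(Z''\) is the lower right block. For given \(r\) and
\(Z''\), this limit is nonzero for some \(f\) of positive weight.

\begin{proposition}\label{prop:regular}
If \(k\geq g-1\), then \(\sigma_\eta(f)\) extends holomorphically to \(S\). If
\(\eta\) is as in Lemma \ref{lem:good-twist} and \((\Phi^rf)(\Psi'')\neq0\),
then the extension does not vanish at the origin.
\end{proposition}

\begin{proof}
Consider the ordinary function
\[
   F(u,Z):=f\bigl(\Omega_{\log}(u)+Z\bigr),
\]
for small nonzero \(u_e\) and symmetric \(Z\) near \(\Psi(0)\). Since the
\(n_e\) span \(\Q^r\oplus0\) and \(\operatorname{Im}\Psi''>0\), the imaginary
part of the argument is bounded below by a positive definite matrix. Thus \(F\)
is defined and bounded. It is single-valued because \(f\) is periodic. It
therefore extends holomorphically across \(\prod u_e=0\), and
\(F(0,\Psi(0))=(\Phi^rf)(\Psi'')\).

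By Proposition \ref{prop:periods},
\[
   \sigma_\eta(f)=\rho^k\,F\bigl(u,\Psi+\rho^{-1}\Xi\bigr)\,
   \varphi_\eta(\mathbf e^2)^{k/2}.
\]
Expand \(F\) in powers of \(\rho^{-1}\Xi\). The expansion stops at order
\(g-1\), because \(\Xi\) has entries in \(J^2\). The factor \(\rho^k\) therefore
clears all denominators. Both assertions now follow from Proposition
\ref{prop:comparison}.
\end{proof}

\subsection{Semiampleness}

\begin{theorem}[Prym lift]\label{thm:lift}
Let \(h\in\{g-1,g\}\), and let \(f\) be a Siegel modular form for
\(\mathrm{Sp}_{2h}(\Z)\) of weight \(k\geq g-1\) divisible by \(4\). Then
\[
   \Lift(f):=\sum_{h(\eta)=h}\sigma_\eta(f)
\]
extends to a global section of \(\cB^k\) on \(\mfX\). These sections have no
common zero. In particular \(\cB\) is semiample.
\end{theorem}

\begin{proof}
The sum is canonical, so it defines a section on the dense open substack of
\(\mfM\) where no even theta characteristic is effective. By Proposition
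\ref{prop:regular}, its pullback to each \(S\) is holomorphic. This pullback is
invariant under the Galois group of \(S\to S_0\), so the section is holomorphic
on \(S_0\). The local extensions agree by density.

Fix \(x\in X\). Choose \(\eta_0\) as in Lemma \ref{lem:good-twist}, put
\(h=h(\eta_0)\), and choose \(f\) with \((\Phi^rf)(\Psi'')\neq0\) for this
twist. Replacing \(f\) by a power, we may assume that its weight is as in the
statement. In a frame of \(\cB\), the values \(s_\eta:=\sigma_\eta(f)(0)\) are
finitely many complex numbers, and \(s_{\eta_0}\neq0\) by Proposition
\ref{prop:regular}. Moreover
\[
   \Lift(f^N)(x)=\sum_{h(\eta)=h}s_\eta^N .
\]
By Newton's identities these power sums cannot vanish for all \(N\geq1\). Since
\(X\) is compact, finitely many lifts have no common zero. Suitable powers of
them generate a single power of \(\cB\).
\end{proof}

\section{The contraction defined by the super Hodge bundle}\label{sec:contraction}

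Let \(T\to X\) be a morphism from a smooth connected projective curve. After a
finite base change, normalize the nodes present in the general fibre. This gives
families \(C_v\to T\) of stable pointed curves with smooth general fibre, of
genus \(g_v\). Let \(R_v\) be the set of markings of \(C_v\) which come from
Ramond nodes. Call \(C_v\) an \emph{odd elliptic component} if \(g_v=1\),
\(R_v=\varnothing\), and its spin structure is odd.

\begin{proposition}\label{prop:curves}
One has \(\deg_T\cB=0\) if and only if the general fibres of \((C_v,R_v)\) are
mutually isomorphic for every \(v\) which is not an odd elliptic component.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:class} and the usual formula for the normal bundle of the
boundary \cite[Chapter XIII]{ACG},
\[
   8\deg_T\cB=\sum_v\beta_v,\qquad
   \beta_v:=12\lambda_v+\sum_{i\in R_v}\psi_i-\delta_{\Ra,v}.
\]
Here \(\lambda_v\) and \(\psi_i\) denote degrees on \(T\), and
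\(\delta_{\Ra,v}\) counts with multiplicity the Ramond nodes in the singular
fibres of \(C_v\). Define \(\delta_{\NS,v}\geq0\) in the same way.

Forgetting an NS marking and stabilizing does not change \(\beta_v\). Indeed,
every normalized component of a fibre has an even number of Ramond special
points. The two other special points on a contracted component therefore have
the same type. If they are nodes, they merge into one node of that type and
their multiplicities add. If they are a node and a marking \(i\), then
\(\psi_i\) and the count of nodes of that type drop by the same amount.

If \(2g_v-2+|R_v|>0\), forget all NS markings. Then
\(\beta_v=\kappa_v+\delta_{\NS,v}\), where \(\kappa_v\) is the degree of the
ample class \(12\lambda-\delta+\sum\psi_i\) on \(\overline{\cM}_{g_v,R_v}\)
\cite[Chapter XIV]{ACG}. So \(\beta_v\geq0\), with equality exactly when the
family is isotrivial.

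If \(g_v=0\) and \(|R_v|\leq2\), forget NS markings until three markings remain.
The family is then constant, and \(\beta_v=0\).

If \(g_v=1\) and \(R_v=\varnothing\), keep one marking. The relation
\(12\lambda=\delta\) on \(\overline{\cM}_{1,1}\) gives
\(\beta_v=\delta_{\NS,v}\). The odd spin structure is Ramond along every
non-separating cycle, so in that case \(\beta_v=0\). A non-isotrivial family
with even spin structure covers the modular curve of even elliptic spin curves.
One of the two cusps of that curve is of NS type, so \(\beta_v>0\).
\end{proof}

\begin{theorem}\label{thm:contraction}
The ring \(R\) is finitely generated, and there is a surjective morphism
\(c:\overline\bM\to\Proj R\) with \(c_*\cO=\cO\). It is an open embedding on the
complement of \(\Delta_\NS\). For \(g\geq3\) it contracts every component of
\(\Delta_\NS\).
\end{theorem}

\begin{proof}
By Theorem \ref{thm:lift}, some \(\cB^d\) is the pullback of \(\cO(1)\) under a
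morphism \(\psi:\mfX\to\PP^n\). The sheaves \(\psi_*\cB^j\) are coherent, and
\[
   R=\bigoplus_{j=0}^{d-1}\ \bigoplus_{k\geq0}
   H^0\bigl(\PP^n,(\psi_*\cB^j)(k)\bigr).
\]
Hence \(R\) is a finite module over the homogeneous coordinate ring of
\(\PP^n\), and so is finitely generated. The morphism \(\psi\) factors through
\(\overline\bM\), and the Stein factorization is
\(\overline\bM\xrightarrow{c}\Proj R\to\PP^n\).

Consider a contracted irreducible curve not contained in \(\Delta_\NS\). Its
general member has only Ramond nodes, so Proposition \ref{prop:curves} shows
that its image in \(\overline M_g\) is a point. This is impossible, since the
coarse space of \(X\) is finite over \(\overline M_g\). Thus the points outside
\(\Delta_\NS\) are isolated in their fibres, and Zariski's main theorem gives
the open embedding.

If \(g\geq3\), the general curve in a component of \(\Delta_\NS\) has one node,
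and its normalization has a component of genus at least two. Moving a branch of
the node along that component gives a non-constant family. It is contracted by
Proposition \ref{prop:curves}.
\end{proof}

\section{The rigidity of odd elliptic tails}\label{sec:rigidity}

From now on \(g\geq3\). Let \((C,L)\) now denote a smooth spin curve of genus
\(g-1\) and parity opposite to \(\eps\). Let \(E_\tau=\C/(\Z+\Z\tau)\) carry its
odd spin structure. Attaching \(E_\tau\) to a point of \(C\) by an NS node
defines a map
\[
   i:C\times\mathbb H\longrightarrow X,
\]
where \(\mathbb H\) is the upper half-plane. Put \(Z_\tau:=i(C\times\{\tau\})\).
We call the closure of \(i(\{p\}\times\mathbb H)\) an \emph{odd pencil}. By
Lemma \ref{lem:class} and Proposition \ref{prop:curves}, on an odd pencil
\begin{equation}\label{eq:pencil}
   \deg\delta_\Ra=12\deg\lambda>0 .
\end{equation}

\subsection{The first-order smoothing}

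\begin{proposition}\label{prop:local-rigidity}
Let \(\phi\) be a section of \(\cO_\mfX^\ev/(J^4)^\ev\) on a neighbourhood of
\(Z_{\tau_0}\), with reduction \(\phi_0\). Then \(\phi_0\circ i\) is constant
near \(C\times\{\tau_0\}\).
\end{proposition}

\begin{proof}
Since \(C\) is compact, \(\phi_0\circ i\) is a function \(a(\tau)\). We pull
\(\phi\) back to an explicit family. The supertranslations
\[
   T_{b,\beta}(z\,|\,\theta):=(z+b+\theta\beta\,|\,\theta+\beta)
\]
preserve the distribution generated by \(\partial_\theta+\theta\partial_z\). The
odd elliptic supercurve \(\mathbb E_{\tau,\zeta}\) is the quotient of
\(\C^{1|1}\) by \(T_{1,0}\) and \(T_{\tau,\zeta}\). Direct substitution gives
\begin{equation}\label{eq:conjugation}
   T_{0,\beta}\,T_{\tau,\zeta}\,T_{0,\beta}^{-1}=T_{\tau+2\zeta\beta,\,\zeta}.
\end{equation}

Let \(z\) be a local coordinate on \(C\) and let \(\vartheta=\sqrt{dz}\), so
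that \((z\,|\,\vartheta)\) is a superconformal chart on the split supercurve of
\((C,L)\). Coordinates centred at the point \((x\,|\,\xi)\) are
\[
   z_1=z-x-\vartheta\xi,\qquad\theta_1=\vartheta-\xi .
\]
Let \((z_2\,|\,\theta_2)\) be the standard coordinates on
\(\mathbb E_{\tau,\zeta}\). Glue the two supercurves by \eqref{eq:NS}, with a
parameter \(t\) satisfying \(t^2=0\). We obtain a family of stable supercurves
over a base \(T\) with coordinates \((x,\tau,t\,|\,\xi,\zeta)\).

Away from the node, this family is the union of the two given supercurves. Let
\(\cO_1,\cO_2\) be the local rings of the two branches. By \eqref{eq:NS}, the
local ring at the node is the subring
\(A\subset\cO_1[z_1^{-1}]\oplus\cO_2[z_2^{-1}]\) spanned over \(\cO_T\) by
\begin{equation}\label{eq:generators}
   z_1\cO_1\oplus z_2\cO_2,\qquad(1,1),\qquad
   (\theta_1,\,-t\theta_2/z_2),\qquad(t\theta_1/z_1,\,\theta_2).
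\end{equation}

Now take a second chart \(z'=G(z)\), \(\vartheta'=s(z)\vartheta\), where
\(s^2=dG/dz\). Write \(s=s(x)\) and \(\ell=\partial_x\log s(x)\). The same point
has coordinates \(x'=G(x)\), \(\xi'=s\xi\). The new centred coordinates satisfy
\(z_1'\cO_1=z_1\cO_1\). Using \(\theta_1'\vartheta\xi=0\), we also have
\[
   \frac{\theta_1'}{z_1'}=\frac{s(z)\vartheta-s(x)\xi}{G(z)-G(x)} .
\]
Expand in \(z-x\), and note that \((z-x)\vartheta=z_1\vartheta\) and
\((z-x)\xi=z_1\xi\). This gives
\[
   \theta_1'\equiv s\theta_1,\qquad
   \frac{\theta_1'}{z_1'}\equiv\frac1s\Bigl(\frac{\theta_1}{z_1}+\ell\xi\Bigr)
   \pmod{z_1\cO_1}.
\]
Put \(t':=st\), \(\beta:=t\ell\xi\), and
\((z_2'\,|\,\theta_2'):=T_{0,\beta}(z_2\,|\,\theta_2)\). Since \(t\beta=0\), we
get, modulo \(z_1\cO_1\),
\begin{align*}
   (\theta_1',\,-t'\theta_2'/z_2')&\equiv s\,(\theta_1,\,-t\theta_2/z_2),\\
   (t'\theta_1'/z_1',\,\theta_2')&\equiv(t\theta_1/z_1,\,\theta_2)+\beta\,(1,1).
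\end{align*}
Moreover \(z_2'\cO_2\subset A\), because
\((0,\theta_2\beta)=(t\theta_1/z_1,\theta_2)\beta\). Thus the primed version of
\eqref{eq:generators} spans a subring of \(A\). It equals \(A\), since the same
relations can be solved for the unprimed generators. By \eqref{eq:conjugation},
the families built from the two charts are therefore isomorphic under the
substitution
\[
   x'=G(x),\qquad\xi'=s\xi,\qquad t'=st,\qquad\zeta'=\zeta,\qquad
   \tau'=\tau+2\ell\,t\zeta\xi .
\]

The base has only two odd coordinates, so \(\phi\) pulls back to it. Write the
pullback as
\[
   a(\tau)+b(x,\tau)\,t+c(x,\tau)\,\zeta\xi+e(x,\tau)\,t\zeta\xi .
\]
Comparing the coefficients of \(t\zeta\xi\) in the two charts gives
\(e=s^2e'+2\ell\,da/d\tau\), that is,
\[
   e\,dx-e'\,dx'=\frac{da}{d\tau}\;d\log\frac{dx'}{dx}.
\]
If \(da/d\tau\neq0\) for some \(\tau\), the local forms \(e\,dx\), divided by
this number, define a holomorphic connection on \(K_C\). This is impossible,
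since \(\deg K_C=2g-4\neq0\).
\end{proof}

\subsection{The absence of poles}

To apply this to functions defined only on \(\mfM\), we need a vanishing
statement. As in \cite{CDN}, the critical case is that of a simple pole.

\begin{lemma}\label{lem:no-poles}
For every \(j\geq1\), the pullback of
\(\bigwedge^2\cF\otimes\cO(j\Delta_\NS)\) to \(C\times\{\tau\}\) has no nonzero
sections.
\end{lemma}

\begin{proof}
The NS gluing map is an immersion of codimension \(1|0\), and its normal bundle
restricts to \(L^{-1}\) on \(C\) \cite[Theorem C and Section 7]{FKP}. Hence the
pullback of \(\cF^\vee\) is \(\mathcal T\oplus\cO_C\). The second summand comes
from the tail, and the fibre of \(\mathcal T\) at \(p\) is
\(H^1(C,L^{-1}(-p))\).

Put \(V:=H^1(C,L^{-1})\), a space of dimension \(2g-4\geq2\). Let
\(\Gamma\subset C\times C\) be the diagonal. Pushing forward the sequence
\(0\to\pr_1^*L^{-1}(-\Gamma)\to\pr_1^*L^{-1}\to L^{-1}\to0\) by \(\pr_2\) gives
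\[
   0\longrightarrow L^{-1}\longrightarrow\mathcal T
   \longrightarrow V\otimes\cO_C\longrightarrow0 .
\]
Up to sign, the connecting map \(V\to H^1(C,L^{-1})\) is restriction to
\(\Gamma\), which is the identity. Set \(U:=V^\vee\oplus\C\). Dualizing and
taking the exterior square, we obtain
\[
   0\longrightarrow{\textstyle\bigwedge^2}U\otimes L^{-j}
   \longrightarrow{\textstyle\bigwedge^2}\cF|_C\otimes L^{-j}
   \longrightarrow U\otimes L^{1-j}\longrightarrow0 .
\]
For \(j\geq2\) both ends have no sections. For \(j=1\) the connecting map
\(U\to\bigwedge^2U\otimes V\) is \(v\mapsto\pm\sum_n(v\wedge e^n)\otimes e_n\),
where \((e_n)\) and \((e^n)\) are dual bases of \(V\) and \(V^\vee\). It is
injective because \(\dim V\geq2\).
\end{proof}

Let \(Y:=\Proj\bigoplus_kH^0(X,\lambda^k)\) be the classical Satake
compactification of \(\bS\), and let \(q:X\to Y\) be the natural map. The
variety \(Y\) is normal, and it is finite over the Satake compactification of
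the moduli of principally polarized abelian varieties. Since \(g\geq3\), the
boundary \(Y\setminus\bS\) has codimension at least two. The map \(q\) contracts
\(Z_\tau\) to a point \(y(\tau)\), which lies over
\(\operatorname{Jac}(C)\times E_\tau\). In particular \(\tau\mapsto y(\tau)\) is
nowhere locally constant.

\begin{theorem}[Rigidity]\label{thm:rigidity}
Let \(W\subset Y\) be open, and let \(\phi\) be an even holomorphic function on
the part of \(\mfM\) lying over \(W\cap\bS\). Then the reduction of \(\phi\)
extends to a holomorphic function \(\phi_0\) on \(W\), and \(\phi_0(y(\tau))\)
is locally constant in \(\tau\).
\end{theorem}

\begin{proof}
The reduction extends by normality. The lifts of \(q^*\phi_0\) to even functions
modulo \(J^4\) form a torsor under \(\bigwedge^2\cF\) on \(q^{-1}(W)\). Realize
this torsor as the preimage of \(1\) in an extension
\(0\to\bigwedge^2\cF\to\mathcal E\to\cO\to0\). Then \(\phi\) gives a section of
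the torsion-free coherent sheaf \(q_*\mathcal E\) over \(W\cap\bS\). By Hartogs'
theorem it extends to a section of the double dual on \(W\). Thus \(\phi\)
modulo \(J^4\) is meromorphic on \(q^{-1}(W)\).

Let \(\Delta^\circ\subset X\) be the stratum of curves consisting of a smooth
curve of genus \(g-1\) and a smooth odd elliptic tail. Its intersection with
\(q^{-1}(W)\) is a union of compact curves \(Z_\tau\), for varying \((C,L)\) and
\(\tau\). Suppose that \(\phi\) modulo \(J^4\) has a pole of order \(j\geq1\)
along a component of this intersection. The leading coefficient is then a
nonzero section of \(\bigwedge^2\cF\otimes\cO(j\Delta_\NS)\) on that component,
contrary to Lemma \ref{lem:no-poles}. Hence \(\phi\) modulo \(J^4\) is
holomorphic near each \(Z_\tau\subset q^{-1}(W)\), and Proposition
\ref{prop:local-rigidity} applies.
\end{proof}

A holomorphic projection of \(\mfM\) would lift every holomorphic function on
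\(W\). Theorem \ref{thm:rigidity} therefore recovers the non-projectedness
theorem of \cite{CDN}.

\subsection{Compactifications and rings of forms}

\begin{corollary}\label{cor:no-satake}
No complex superspace with reduction \(Y\) restricts to \(\bM\) over \(\bS\). If
\(g\geq5\), no projective scheme contains \(\bM\) as a dense open subscheme with
complement of codimension at least two.
\end{corollary}

\begin{proof}
On such a superspace, every germ of a holomorphic function on \(Y\) would lift
to an even function. This contradicts Theorem \ref{thm:rigidity} at the points
\(y(\tau)\).

Suppose that \(\mathbf N\) is a projective scheme as in the second assertion.
Let \(Y'\) be the normalization of its reduction, and let \(\mathcal A\) be
ample on \(Y'\). Putman proved that \(\Pic(\bS)\otimes\Q\) has rank one for
\(g\geq5\) \cite{Putman}. Hence \(\mathcal A^m\simeq\lambda^n\) on \(\bS\), with
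\(m>0\) and \(n\) sufficiently divisible. Both \(Y\) and \(Y'\) are normal with
boundary of codimension at least two, so
\[
   \bigoplus_{k\geq0}H^0(Y',\mathcal A^{mk})
   =\bigoplus_{k\geq0}H^0(\bS,\lambda^{nk})
   =\bigoplus_{k\geq0}H^0(Y,\lambda^{nk}).
\]
Therefore \(n>0\) and \(Y'=Y\). Apply Theorem \ref{thm:rigidity} to the local
functions on \(\mathbf N\). It shows that the finite map \(Y\to\mathbf N\) is
constant on the curve \(y(\tau)\), a contradiction.
\end{proof}

\begin{corollary}\label{cor:slope}
If a semiample line bundle on \(\mfX\) has class \(a\lambda-b\delta_\Ra\) on
\(X\), then \(a=12b\).
\end{corollary}

\begin{proof}
A power of the bundle defines a morphism \(\psi:\mfX\to\PP^n\). The classes
\(\lambda\) and \(\delta_\Ra\) have degree zero on \(Z_\tau\), so \(\psi\)
contracts \(Z_\tau\). Apply Proposition \ref{prop:local-rigidity} to affine
coordinates near the image point. It follows that \(\psi\) contracts the odd
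pencils, and \eqref{eq:pencil} gives \(a=12b\).
\end{proof}

\begin{corollary}\label{cor:not-fg}
The ring \(R^\circ:=\bigoplus_{k\geq0}H^0(\mfM,\cB^k)\) is not finitely
generated.
\end{corollary}

\begin{proof}
Choose \(d>0\) so divisible that \(\cB^{8d}\) is globally generated, that
\(\cB^{8d}|_X\simeq\lambda^{12d}(-d\Delta_\Ra)\), and that
\(\lambda^{12d}=q^*\cO_Y(1)\) with \(\cO_Y(1)\) very ample. We may also assume
that \(\cO_Y(1)\) has a nonzero section \(f\) vanishing on \(Y\setminus\bS\).
Put \(M:=\bigoplus_jH^0(Y,\cO_Y(j))\). Reduction followed by Hartogs extension
maps \(\bigoplus_jR^\circ_{8dj}\) onto a graded subring \(M'\subset M\). If
\(R^\circ\) is finitely generated, then \(M'\) is generated in degrees at most
some \(m\).

Let \(y_\infty\) be the limit of \(y(\tau)\) as \(\tau\to i\infty\). It lies in
\(q(\Delta_\Ra)\). Take a section of \(\cB^{8d}\) on \(\mfX\) which is nonzero
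at some point \(i(p,\tau)\). Its image \(s_0\in M'_1\) vanishes at \(y_\infty\),
but not identically on the curve \(y(\tau)\). For \(s\in M'_j\), Theorem
\ref{thm:rigidity} shows that \(s/s_0^j\) is constant on this curve. Hence every
element of \(M'\) of positive degree vanishes at \(y_\infty\), and every element
of \(M'_j\) vanishes there to order at least \(j/m\).

We claim, on the other hand, that \(f^NM\subset M'\) for some \(N\). The set
\(\{f\neq0\}\subset\bS\) is affine, so higher coherent cohomology vanishes on
the corresponding open substack. Over it there are therefore an algebraic
projection \(\varpi\) and a lift \(\hat f\) of \(f\) to \(\cB^{8d}\). Each
\(s\in M_j\) then has the lift \(\hat s:=\hat f^j\,\varpi^*(s/f^j)\) over
\(\{f\neq0\}\).

Cover \(\mfM\) by finitely many split affine \'etale charts on which \(\cB\) is
trivial. On each of them, \(\varpi^*\) is a differential operator whose
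coefficients have poles only along \(f=0\). Also \(\hat f=(1+\mu)\varpi^*f\),
where \(\mu\) is nilpotent with poles only along \(f=0\). Thus
\(\hat s=(1+\mu)^j\varpi^*s\). The pole order of \((1+\mu)^j\) is bounded
independently of \(j\). So \(\hat s\) is regular whenever \(s\) is divisible by
a sufficiently high fixed power \(f^N\), which proves the claim.

Take \(s_1\in M_1\) with \(s_1(y_\infty)\neq0\). The elements
\(f^Ns_1^j\in M'_{N+j}\) all vanish to the same finite order at \(y_\infty\).
For large \(j\) this contradicts the lower bound \((N+j)/m\).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The parity \(\eps\) was arbitrary throughout. Semiampleness of \(\cB\) is
Theorem \ref{thm:lift}. Finite generation and the second item follow from
Theorem \ref{thm:contraction}, together with the irreducibility of
\(\Delta_\Ra\).

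In the third item, the two statements on compactifications are Corollary
\ref{cor:no-satake}. For the statement on line bundles, Lemma \ref{lem:class}
gives
\[
   a\lambda-b\delta_\Ra=(a-12b)\lambda+8b\,\cB|_X .
\]
When \(a\geq12b\geq0\), this is a sum of semiample classes on \(X\). If
\(a=12b\), a positive multiple lifts to a power of \(\cB\), which is semiample
on \(\mfX\). The converse is Corollary \ref{cor:slope}.

The fourth item is Corollary \ref{cor:not-fg}.
\end{proof}

\end{document}
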